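\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thry}{Theorem}
\newtheorem{pr}[thry]{Proposition}
\newtheorem{co}[thry]{Corollary}
\newtheorem{dt}[thry]{Definition}
\newtheorem{lm}[thry]{Lemma}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\lk{\operatorname{lk}}\def\eps{\varepsilon}
\def\pf{\noindent{\bf Proof: }}
\def\qed{\hfill$\blacksquare$\bigskip}

\begin{document}
\title{Action, linking and volume for Hamiltonian flows in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper relates the periodic orbits on a compact energy surface in $\R^4$ to the volume which the surface encloses. We do not assume that the surface is of contact type, and the results concern the given Hamiltonian, not a perturbation of it.

Let $\omega=d\lambda$ be the standard symplectic form, and let $Y_s=H^{-1}(s)$ be compact connected regular levels of a smooth function $H$. A periodic orbit $\gamma$ has a period $T(\gamma)$ and an action $A(\gamma)=\int_\gamma\lambda$. The number $h(s)=\int_{Y_s}\lambda\wedge\omega$ is twice the enclosed volume. It is also the helicity of the flow, which on a homology sphere is the mean linking number of long trajectories [A].

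The question is whether periodic orbits suffice in this description. For volume preserving Anosov flows they do [C], [CS]. For Reeb flows, the volume is a limit of normalized actions of orbit sets selected by embedded contact homology [CHR]. Inequalities between volume, actions and linking numbers were proved for Reeb flows with a disc or an annulus as surface of section [H], [W], and for Reeb flows whose Liouville measure can be approximated by periodic orbits [BHS], which is a generic property [I]. Without a contact hypothesis it is known that almost every level carries a periodic orbit [HZ], [S], and even two [P]. To our knowledge, no formula connecting the orbits on such a level with the volume was available.

Our main result is the following action-linking formula (Theorem 8). For almost every $s$ there are finite non-negative combinations $\nu_n$ of periodic orbits on $Y_s$, of bounded total period, such that
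$$A(\nu_n)\longrightarrow h(s)\ ,\qquad \lk(\nu_n,\gamma)\longrightarrow A(\gamma)\ .$$
The second relation holds for every non-degenerate null-homologous orbit $\gamma$, and for every null-homologous orbit when $H$ is real analytic. The Liouville measure satisfies the same two identities [BHS], but in general it is not a limit of periodic orbits.

The formula gives the inequalities between volume, action and linking on almost every level (Corollary 14). In the last section we prove that it also determines the volume (Theorem 17): if $H$ is real analytic and its levels are rational homology spheres, then, for almost every $s$, the volume enclosed by $Y_s$ can be computed from the periods, actions and linking numbers of the periodic orbits alone. The same holds for smooth $H$ on almost every level all of whose orbits are non-degenerate. We do not treat degenerate orbits of non-analytic Hamiltonians, nor the exceptional levels.

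As in [FH] and [P], we find periodic orbits by slicing pseudoholomorphic curves in $\P^2$ along a stretched band of levels. The curves come from the Seiberg-Witten wall crossing formula. Two further steps control the slices. We force the curves to be equidistributed outside the band, by prescribing multiple points on a suitable lattice. Inside the band, we use positivity of intersections with a cylinder of periodic orbits.

\section{Linking with a periodic orbit}

Let $X$ be a nowhere vanishing vector field, with flow $\varphi^a$, on a closed connected oriented 3-manifold $Y$. By an \underline{orbit} we mean a simple periodic orbit $\gamma$, and we identify it with the invariant measure of mass $T(\gamma)$ which it carries. An \underline{orbit set} is a finite sum $\nu=\sum w_\gamma\gamma$ with real weights $w_\gamma\geq0$. Functions of orbits are extended linearly to orbit sets. Homology has real coefficients, and measures are finite and positive.

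Choose oriented coordinates $(t,z)\in\R/\Z\times\C$ near $\gamma=\{z=0\}$ with $X=T(\gamma)^{-1}\partial_t$ along $\gamma$, and write $z=|z|e^{2\pi i\vartheta}$. Let $Y_\gamma$ be the real blow up of $Y$ along $\gamma$ [F]. Its boundary is the torus with coordinates $(t,\vartheta)$. The field $X$ lifts to $Y_\gamma$, and the boundary flow permutes the meridians $\{t={\rm const}\}$. By Poincar\'e's theory of the rotation number, for every closed 1-form $\beta$ on the boundary the time averages of $\beta(X)$ converge uniformly to a constant $\langle\beta\rangle$.

\begin{dt} Let $\gamma$ be null-homologous. A \underline{linking form} for $\gamma$ is a smooth closed 1-form $\beta$ on $Y_\gamma$ with period 1 on the meridians. For an invariant measure $\mu$ we put
$$\lk(\mu,\gamma):=\int_{Y\setminus\gamma}\beta(X)\,d\mu+\mu(\gamma)\langle\beta\rangle\ .$$
\end{dt}

Adding an exact form to $\beta$ does not change this number. Any other choice of $\beta$ changes it by $\int\alpha(X)d\mu$, with $\alpha$ a closed form on $Y$. If $b_1(Y)=0$, then $\lk(\gamma',\gamma)$ is the usual linking number for $\gamma'\ne\gamma$, and $\lk(\gamma,\gamma)$ is the rotation number of the linearized flow in the Seifert framing, as in [G].

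\begin{lm} For every $\delta>0$ there is a closed form $\eta=\eta_1d\vartheta+\eta_2dt$ on $\partial Y_\gamma$ with period 1 on the meridians, $\eta_1>0$ and $|\eta(X)|<\delta$. After adding an exact form, a linking form equals $\kappa\,dt+\eta$ near $\partial Y_\gamma$, with $\kappa\in\R$.
\end{lm}
\pf Take $\eta=\frac1S\int_0^S(\varphi^a)^*d\vartheta\,da-T(\gamma)\langle d\vartheta\rangle dt$ with $S$ large. We have $\eta_1>0$ because the flow preserves the oriented meridians. The second assertion holds since $\beta-\eta$ has period 0 on the meridians.
\qed

Let ${\cal T}$ be a tube around $\gamma$ on which $\beta=\kappa\,dt+\eta$ and $|\eta(X)|\leq\delta$. Let $f:Y\to[0,1]$ be smooth, equal to 0 near $\gamma$ and to 1 outside a compact subset of ${\cal T}$. Then $b:=\beta-(1-f)\eta$ is a smooth form on $Y$, and the definition gives
$$\Big|\lk(\mu,\gamma)-\int b(X)\,d\mu\Big|\leq\delta\,\mu(Y)\ .\eqno(1)$$
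This inequality remains true for every nowhere vanishing field which is tangent to $\gamma$ and satisfies the same bound on ${\cal T}$.

\begin{lm} i) $\lk(\mu,\gamma)$ is weakly continuous in $\mu$.\\
ii) Let $\gamma_i$ be orbits which converge smoothly to $\gamma$ as embedded loops. For suitable linking forms one has $|\lk(\mu,\gamma_i)-\lk(\mu,\gamma)|\leq\delta_i\,\mu(Y)$ for all $\mu$, with $\delta_i\to0$.
\end{lm}
\pf {\sl i)} follows from (1). For {\sl ii)}, choose diffeomorphisms $g_i\to{\rm id}$ with $g_i(\gamma)=\gamma_i$, and use the forms $g_{i*}\beta$. The fields $g_i^*X$ are tangent to $\gamma$, and their lifts to $Y_\gamma$ converge uniformly to the lift of $X$. For large $i$ we can therefore apply (1) to them, with $2\delta$ in place of $\delta$.
\qed

\section{Equidistributed pseudoholomorphic curves}

Identify the ball $B=\{\pi|z|^2<1\}\subset\C^2$ symplectically with the complement of a line in $\P^2$. Lines have area 1, and $\int_{\P^2}\omega^2=1$. We denote by $i$ the linear complex structure on $B$. A $J$-curve is a $J$-holomorphic map from a closed, possibly disconnected, Riemann surface which is non-constant on each component.

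\begin{pr} Let $J$ be a compatible almost complex structure on $\P^2$ which equals $i$ near $N$ points of $B$. If $d,m$ are positive integers with $d(d+3)\geq Nm(m+1)$, then there is a $J$-curve of degree $d$ with multiplicity at least $m$ at each of these points.
\end{pr}
\pf Let $M$ be the complex blow up at the points. The lift of $J$ is compatible with a symplectic form $\tilde\omega$ for which the exceptional curves $e_k$ have very small area. Let $l$ be the class of a line, $K$ the canonical class, and $a=d\,l-m\sum e_k$. Then $a^2-K\cdot a\geq0$ and $\tilde\omega\cdot(K-a)<0$.

Since $b_+(M)=1$ and $b_1(M)=0$, the two Seiberg-Witten invariants of the $Spin^c$-structure defined by $a$ differ by $\pm1$. This is the wall crossing formula [KM], [LL], [OT]. Up to sign, these two numbers are the invariants of $a$ and of $K-a$ in the chamber determined by $\tilde\omega$. By [T], a non-zero class with non-zero invariant in this chamber is represented by a curve, for every compatible almost complex structure. This is impossible for $K-a$, so $a$ is represented.

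Write the curve as $C'+\sum n_ke_k$, where $n_k\geq0$ and $C'$ contains no $e_k$. Then $C'\cdot e_k=m+n_k$, and the image of $C'$ in $\P^2$ has the required properties.
\qed

A very general complex 2-torus has trivial N\'eron-Severi group, hence contains no curves. Fix such a torus $\C^2/\Lambda$, scaled so that $\int_{\C^2/\Lambda}\omega^2=1$, and put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Tori without curves were used in a similar way for packing problems in [LMS].

\begin{lm} Let $\omega'$ be a constant positive $(1,1)$-form with $\omega'^2>\omega^2$. There is a smooth $\Lambda$-periodic function $u$ on $\C^2\setminus\Lambda$ with $\omega'+dd^cu\geq0$ and $u=\log|z|^2+O(1)$ near 0.
\end{lm}
\pf The only curve on the blow up of the torus at 0 is the exceptional curve $e$. The class $[\omega']-[e]$ has positive square, and it is positive on $e$ and on the K\"ahler classes $[\omega']-\eps[e]$ with $\eps$ small. By the Nakai-Moishezon criterion for K\"ahler surfaces [B], [L], it contains a K\"ahler form $\omega''$. Define $u$ by the equation of currents $\omega''+[e]=\omega'+dd^cu$.
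\qed

\begin{pr} Let $\Omega$ be a relatively compact open subset of $B$, and put $v=\int_{\P^2\setminus\Omega}\omega^2$. Fix $\delta\in(0,1)$ and finitely many bounded continuous real 2-forms $\sigma$ on $\Omega$. There is a degree $d$ with the following property: for \underline{every} compatible $J$ which equals $i$ on $\Omega$, there is a $J$-curve $C$ of degree $d$ with
$$\frac1d\int_{C\setminus\Omega}\omega\leq(1+\delta)v\ ,\eqno(2)$$
$$\Big|\frac1d\int_{C\cap\Omega}\sigma-\int_\Omega\sigma\wedge\omega\Big|\leq c\,\big(\sqrt v\,\|\sigma\|_{L^2}+v\,\|\sigma\|_\infty\big)\eqno(3)$$
for each of the forms $\sigma$. Here $c$ is an absolute constant.
\end{pr}
\pf The set $\Omega\cap\frac1n\Lambda$ has at most $v'n^4$ points for some $v'<1$ and all large $n$. Fix $m\geq v'/(1-v')$ and put $d=mn^2$. Proposition 4 gives a $J$-curve $C$ of degree $d$ with multiplicity at least $m$ at these points. We let $n\to\infty$. All error terms below are uniform in $J$ and $C$.

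Let $\psi\geq0$ be smooth with compact support in $\Omega$, let $\omega'$ and $u$ be as in Lemma 5, and put $u_n(z)=n^{-2}u(nz)$. On the domain of $C$, over $\Omega$, the current $\omega'+dd^cu_n$ is a positive measure. Its mass over each point of $\frac1n\Lambda$ is at least $mn^{-2}$. Hence
$$\frac1d\int_C\psi\,\omega'+\frac1d\int_Cu_n\,dd^c\psi\ \geq\ n^{-4}\sum_{p\in\frac1n\Lambda}\psi(p)\ =\ \int\psi\,\omega^2+o(1)\ .$$
For a ball $B_r(p)\subset\Omega$, monotonicity of area gives
$$\int_{C\cap B_r(p)}\log\frac{r}{|z-p|}\ \omega\leq\frac12\int_{C\cap B_r(p)}\omega\ .$$
Applying this to disjoint balls of radius ${\rm const}/n$ around the lattice points, we see that the term containing $u_n$ is $O(n^{-2})$. By homogeneity in $\omega'$ we obtain
$$\frac1d\int_C\psi\,\omega'\ \geq\ \int\psi\,\sqrt{\omega'^2/\omega^2}\ \omega^2-o(1)\eqno(4)$$
for all constant positive $(1,1)$-forms $\omega'$. A partition of unity extends (4) to continuous positive $(1,1)$-forms.

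Now choose $\psi\leq1$ with $1-\int\psi\,\omega^2<(1+\delta)v$. Since $C$ has area $d$, the case $\omega'=\omega$ gives $\frac1d\int_C(1-\psi)\omega\leq(1+\delta)v$ for large $n$. This proves (2), and it shows that $(1-\psi)\sigma$ contributes $O(v\|\sigma\|_\infty)$ to (3).

We may assume that $\sigma$ has type $(1,1)$, since the other components contribute nothing. Apply (4) to $\omega'=\omega\pm t\sigma$, where $0<t\leq c'/\|\sigma\|_\infty$ with a small absolute constant $c'$. Expanding the square root and using $\frac1d\int_C\psi\omega\leq1$, we find
$$\pm\Big(\frac1d\int_C\psi\sigma-\int\psi\,\sigma\wedge\omega\Big)\geq-\frac{2v}t-c''t\,\|\sigma\|_{L^2}^2-o(1)\ .$$
The choice $t=\min(\sqrt v/\|\sigma\|_{L^2},\,c'/\|\sigma\|_\infty)$ gives (3).
\qed

\section{The action-linking formula}

Let $U\subset\R^4$ be open, and let $H:U\to I$ be a smooth proper submersion onto an open interval, with connected fibers $Y_s$. Each $Y_s$ bounds a compact domain $W_s$ and carries the boundary orientation. We assume that $H$ increases outwards. Up to the sign of $H$, every compact regular component of a level set belongs to such a family. Define $X$ by $\omega(X,\cdot)=-dH$, and put $h(s)=\int_{W_s}\omega^2$.

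\begin{dt} An orbit is \underline{regular} if $H$ is real analytic, or if its linearized return map in $Y_s$ does not have the eigenvalue 1.
\end{dt}

\begin{thry} For almost every $s\in I$ there are orbit sets $\nu_n$ on $Y_s$ with the following properties:\\
i) $\limsup T(\nu_n)\leq h'(s)$, \ $A(\nu_n)\to h(s)$, \ and $[\nu_n]\to0$ in $H_1(Y_s)$.\\
ii) $\lk(\nu_n,\gamma)\to A(\gamma)$ for every regular null-homologous orbit $\gamma\subset Y_s$.
\end{thry}

Because $[\nu_n]\to0$, assertion {\sl ii)} does not depend on the choice of linking forms.

We will deduce the theorem from a statement about finitely many orbits. An \underline{orbit cylinder} over an open interval $I'\subset I$ is a surface $Z=\bigcup_{s\in I'}\gamma_s$ formed by a smooth family of orbits $\gamma_s\subset Y_s$. If these are null-homologous, we fix a closed form $\beta$ on the real blow up of $H^{-1}(I')$ along $Z$ which restricts to a linking form on each level.

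\begin{pr} Fix $\eps>0$, finitely many disjoint cylinders of null-homologous orbits over $I'$, and finitely many closed 1-forms $\alpha$ on $H^{-1}(I')$. For almost every $s\in I'$ there is an orbit set $\nu$ on $Y_s$ with
$$T(\nu)\leq h'(s)+\eps,\quad|A(\nu)-h(s)|\leq\eps,\quad\Big|\int_\nu\alpha\Big|\leq\eps,\quad|\lk(\nu,\gamma_s)-A(\gamma_s)|\leq\eps$$
for all these forms and cylinders.
\end{pr}

In the next two subsections we fix $s_1\in I'$ and write $Y=Y_{s_1}$, $W=W_{s_1}$. After a dilation we may assume $W\subset B$. We also fix a small $\delta>0$. The constructions are described for one cylinder $Z$, with $\gamma=\gamma_{s_1}$. They are carried out for all cylinders at once, in disjoint neighborhoods of the orbits.

\subsection{A model near an orbit cylinder}

The cylinder $Z$ is symplectic. The symplectic neighborhood theorem gives coordinates $(p,t,z)$ near $\gamma$ with $Z=\{z=0\}$, $\gamma=\{p=0,\,z=0\}$ and
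$$\omega=dp\wedge dt+d\rho_0\wedge d\vartheta\ ,\qquad H=G(p)+\rho_0\,Q(p,t,\vartheta)+O(|z|^3)\ .$$
Here $\rho_0=\pi|z|^2$ and $G'>0$. There is no term linear in $z$, because $X$ is tangent to $Z$. On the boundary of the blow up we have $X=G'\partial_t+Q\partial_\vartheta$.

Choose $\eta$ as in Lemma 2, and arrange that $\beta=\kappa\,dt+\eta$ near $\gamma$. Put
$$\rho:=\rho_0/\eta_1\ ,\qquad q:=p-\eta_2\rho\ ,\qquad R:=H-G(q)\ .$$
Then $q\,dt+\rho\,\eta=p\,dt+\rho_0\,d\vartheta$ and $R=\rho\,\eta(X)+O(|z|^3)$. Hence there is a neighborhood ${\cal T}$ of $\gamma$ in $\R^4$ such that on ${\cal T}\setminus Z$
$$\omega=dq\wedge dt+d\rho\wedge\eta\ ,\qquad|\eta(X)|\leq\delta\ ,\qquad|R|\leq\delta\rho\ .\eqno(5)$$
The forms $d\rho$, $dR$ and $dq-dp$ are $O(|z|)$, and $\eta=O(|z|^{-1})$. Let $e_q,e_t,e_\rho,e_\eta$ be the frame dual to $dq,dt,d\rho,\eta$. The Hamiltonian fields of $q$ and $\rho$ are $e_t$ and $e_\eta$. We have $e_q=\partial_p$ and $e_t=\partial_t+O(|z|)$.

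Let $\ell>0$ be a small parameter, and put $r_0=\ell^{3/4}$. Define the band $E_0$ and the compact set $E$ by
$$E_0:=\{|H-s_1|\leq(1+\delta)\ell\}\ ,\qquad E:=E_0\cup\{|q|\leq3\sqrt\ell,\ \rho\leq3r_0\}\ .$$
By (5), we have $|q|<\sqrt\ell$ on $E_0\cap\{\rho\leq3r_0\}$. For $j\geq1$ choose a smooth function $r_j(q)$ with values in $(0,r_0]$, equal to $r_0/j$ for $|q|\leq\sqrt\ell$ and to $r_0$ for $|q|\geq2\sqrt\ell$. We regard $r_0$ as a constant function.

Fix three cut-off functions with values in $[0,1]$. The first, $F$, is non-decreasing, equal to 0 on $(-\infty,1]$ and to 1 on $[2,\infty)$. The second, $\chi$, has support in $[\frac12,3]$ and equals 1 near $[1,2]$. The third, $\zeta=\zeta(H)$, equals 1 near $Y$ and is supported in a band whose intersection with $Z$ lies in ${\cal T}$. None of them depends on $\ell$. Put
$$b_j:=\zeta\cdot\Big(\beta-\big(1-F(\rho/r_j(q))\big)\eta\Big)\quad(j\geq0)\ ,$$
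$$H_j:=H-\chi(j\rho/r_0)R\quad(j\geq1)\ .$$
For small $\ell$, each $b_j$ is a smooth 1-form with compact support in $B$, and $b_j=b_0$ outside $E$. We use $H_j$ only on $E_0$, and we denote its Hamiltonian field by $X_j$. From now on, $o(1)$ stands for a quantity which tends to 0 with $\ell$, uniformly in $j$ and in the level.

\begin{lm} i) $\|db_0\|_\infty$ and $\|db_0\|_{L^2}^2$ are $O(r_0^{-1})$, and $\int_Yb_0\wedge\omega=A(\gamma)+o(1)$.\\
ii) For fixed $\ell$ we have $H_j\to H$ in $C^1$, and $|b_j(X_j)-b_0(X)|\leq c_0\delta$ on $E_0$ for large $j$. Here $c_0$ depends only on $\chi$.\\
iii) On $E$, the form $db_j$ vanishes outside $S_j:=E\cap\{r_j\leq\rho\leq2r_j\}$. On $S_j$ it is non-negative on the complex lines of every compatible $J$ which preserves the symplectic plane
$$P_j:={\rm span}\big(e_q+\rho\,(r_j'/r_j)\,e_\rho\ ,\ e_t\big)\ .$$
\end{lm}
\pf {\sl i)} The term of $db_0$ containing $d\zeta$ is $O(r_0^{-1/2})$. The other term is $\zeta r_0^{-1}F'd\rho\wedge\eta$, which is $O(r_0^{-1})$ and has support of volume $O(r_0)$. Next, $\int_Yb_0\wedge\omega=\int_Ydb_0\wedge\lambda$. The form $db_0|_Y$ has integral 1 over each disc $\{t={\rm const}\}$, and $d\rho\wedge\eta=d\rho_0\wedge d\vartheta+O(|z|)$. It therefore converges to the current of integration over $\gamma$.

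{\sl ii)} We have $X_j=X-\chi X_R-(jR/r_0)\chi'e_\eta$. The correction is $O(|z|)$ and is supported in $\{\rho\leq3r_0/j\}$, which gives the convergence. Since $X_R=X-G'(q)e_t$, we have $\eta(X_R)=\eta(X)$. Thus (5) implies $|\eta(X_j)|\leq(1+3\|\chi'\|_\infty)\delta$. Near $Z$,
$$b_j(X_j)-b_0(X)=\kappa\,dt(X_j-X)+F(\rho/r_j)\eta(X_j)-F(\rho/r_0)\eta(X)\ .$$
Away from $Z$ this difference tends to 0 uniformly.

{\sl iii)} On $E$ we have $\zeta=1$, and $db_j$ is a non-negative multiple of the form $(d\rho-\rho\,(r_j'/r_j)dq)\wedge\eta$. This form has kernel $P_j$, and its product with $\omega$ is positive. So it is a positive multiple of the pull-back of $\omega$ under the projection onto the symplectic complement of $P_j$. This projection is $J$-linear.
\qed

\subsection{Stretching the band}

Let $B'\subset B$ be a smaller concentric open ball with $\int_{\P^2\setminus B'}\omega^2=\ell^2$, and put
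$$\Omega:=B'\setminus E\ ,\qquad\Omega^-:=W\setminus E\ .$$
The set $\Omega^-$ is open and closed in $\Omega$, and
$$v=\int_{\P^2\setminus\Omega}\omega^2=2\ell\,(1+\delta)h'(s_1)+O(\ell^{5/4})\ .\eqno(6)$$
Let $d$ be the degree given by Proposition 6 for the forms $\omega$, $db_0$, $d(\zeta\alpha)$ and their products with the characteristic function of $\Omega^-$. It does not depend on $j$. Since $v/r_0=O(\ell^{1/4})$, Lemma 10 {\sl i)} shows that the right hand side of (3) is $o(1)$ for all these forms.

For large $j$, the set $N_j:=\{x\in E_0:\ |H_j(x)-s_1|\leq\ell\}$ lies in the interior of $E_0$. Near $N_j\cap S_j$ the function $r_j$ is constant and $H_j=G(q)$. Choose a vector field $V$ near $N_j$ with $dH_j(V)=1$, equal to $e_q/G'(q)$ near $S_j$. Then $\omega(V,X_j)=1$, and the plane spanned by $V$ and $X_j$ equals $P_j$ near $N_j\cap S_j$. Let $\xi$ be the symplectic complement of this plane, and put $\tau:=\omega(V,\cdot)$.

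\begin{lm} For large $j$ and every $L>0$ there is a compatible $J$ on $\P^2$, equal to $i$ on $\Omega$, such that:\\
i) On $N_j$ we have $JV=LX_j$, and $J|_\xi$ does not depend on $L$.\\
ii) On the complex lines over $E$ we have $db_j\geq-c_1r_0^{-1}\omega$, with $c_1$ independent of $\ell$, $j$ and $L$.
\end{lm}
\pf The planes ${\rm span}(V,X_j)$ and $P_j$ form one symplectic plane field near $N_j\cup S_j$. Choose $J$ satisfying {\sl i)} and preserving this field near $N_j\cup(S_j\cap\{|q|\leq2\sqrt\ell\})$. This is a compact subset of the interior of $E$, and $db_j\geq0$ there by Lemma 10 {\sl iii)}.

On the rest of $S_j$ we have $b_j=b_0$, and $P_j={\rm span}(e_q,e_t)$ lies in a fixed compact set of symplectic planes. The compatible complex structures at a point form a symmetric space of non-positive curvature. So we can interpolate along geodesics to $i$, as $|q|$ goes from $2\sqrt\ell$ to $3\sqrt\ell$, within a fixed compact set. Now {\sl ii)} follows from Lemma 10 {\sl i)}. Finally, $J$ extends to $\P^2$ by contractibility.
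\qed

Let $C_j$ be a $J$-curve of degree $d$ satisfying (2) and (3). The value of $L$ will be fixed below. For $|s-s_1|<\ell$, let $W_s^j$ be the compact domain bounded by $\{H_j=s\}$, so that $W_s^j\setminus E=\Omega^-$. Almost every $s$ is a regular value of all the functions $H_j|_{C_j}$. For such $s$, the slice $\Gamma_{j,s}:=\partial(C_j\cap W_s^j)$ is a finite union of oriented loops.

\begin{lm} Uniformly in $L$,
$$\frac1d\int_{\Gamma_{j,s}}\lambda=h(s_1)+o(1),\quad\frac1d\int_{\Gamma_{j,s}}\alpha=o(1),\quad\frac1d\int_{\Gamma_{j,s}}b_j=A(\gamma)+o(1)\ .$$
\end{lm}
\pf The first integral is the area of $C_j\cap W^j_s$, so the first formula follows from (2) and (3). The second integral equals $\int_{C_j\cap\Omega^-}d(\zeta\alpha)$. Here we use (3) and $\int_Wd(\zeta\alpha)\wedge\omega=\int_Y\alpha\wedge d\lambda=0$.

For the third formula, note that $\int_E|db_0\wedge\omega|=O(v/r_0)=o(1)$. As $C_j$ is closed, Stokes' theorem and (3) give
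$$\frac1d\int_{C_j\cap E}db_j=-\frac1d\int_{C_j\cap\Omega}db_0=-\int_\Omega db_0\wedge\omega+o(1)=o(1)\ .$$
Split the left hand side into the parts inside and outside $W_s^j$. By Lemma 11 {\sl ii)} and (2), each part is at least $-2c_1v/r_0$. Hence each part is $o(1)$, and
$$\frac1d\int_{\Gamma_{j,s}}b_j=\frac1d\int_{C_j\cap\Omega^-}db_0+o(1)=\int_Wdb_0\wedge\omega+o(1)=\int_Yb_0\wedge\omega+o(1)\ .$$
Lemma 10 {\sl i)} completes the proof.
\qed

On $N_j$ we have $\omega=dH_j\wedge\tau+\omega|_\xi$, and both terms are non-negative on complex lines. Moreover $\tau\circ J=L\,dH_j$, so $\tau$ is positive along the slices. Put $T_j(s):=\int_{\Gamma_{j,s}}\tau$. The coarea formula and (2) give
$$\int_{s_1-\ell}^{s_1+\ell}T_j(s)\,ds\leq(1+\delta)\,v\,d\ .\eqno(7)$$
In the metric defined by $J$, the form $dH_j$ has length $L^{-1/2}$. Therefore, if $\theta$ is a 1-form with $\theta(X_j)=0$, then $|dH_j\wedge\theta|\leq c_\theta L^{-1/2}\omega$ on complex lines, with $c_\theta$ independent of $L$. Let $dx$ be the tautological $\R^4$-valued 1-form. Using the coarea formula again, we fix $L=L_j$ so large that
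$$e_j(s):=\int_{\Gamma_{j,s}}\big(|dx-X_j\tau|+|b_j-b_j(X_j)\tau|\big)$$
has integral at most $2^{-j}$ with respect to $s$. Then $e_j(s)\to0$ for almost every $s$.

\begin{lm} Suppose that $e_j(s)\to0$ and $\liminf T_j(s)<\infty$. Along a subsequence, the measures $\tau|_{\Gamma_{j,s}}$ converge weakly to an orbit set on $Y_s$ of total period $\liminf T_j(s)$.
\end{lm}
\pf Pass to a subsequence realizing the lower limit, and parametrize the loops $x$ of $\Gamma_{j,s}$ by $\tau$. The errors $\|\dot x-X_j(x)\|_{L^1}$ have sum at most $e_j(s)$.

Since $X_j\to X$ uniformly and $X$ has no zeros, there is $T_0>0$ such that, for large $j$, the scalar product $X_j(x(\cdot))\cdot X(x(0))$ has a fixed positive lower bound on each loop of period at most $T_0$. As $\int\dot x=0$, the period of such a loop is bounded by a constant times its error. The total period of these loops thus tends to 0.

The other loops are bounded in number and period. They satisfy $x(a)-x(0)-\int_0^aX(x)\to0$ uniformly. By Gronwall's inequality, a subsequence converges uniformly to closed trajectories of $X$, possibly multiply covered. These lie in $Y_s$ because $H_j\to H$.
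\qed

\subsection{Proof of the formula}

\noindent{\bf Proof of Proposition 9:} Fix $s_1\in I'$, and choose $\delta$ such that
$$(1+\delta)^2h'(s_1)<h'(s_1)+\frac\eps4\ ,\qquad(c_0+1)\,\delta\,(h'(s_1)+\eps)<\frac\eps2\ .$$
By (6), (7) and Fatou's lemma, the mean value of $\liminf_jT_j(s)/d$ over $[s_1-\ell,s_1+\ell]$ is at most $h'(s_1)+\eps/4$ when $\ell$ is small. Hence this function is at most $h'(s_1)+\eps/2$ on a measurable set of measure at least $c_2\ell$, where $c_2>0$ does not depend on $\ell$.

For almost every $s$ in this set, divide the orbit set of Lemma 13 by $d$, and call the result $\nu$. Lemma 12 gives $A(\nu)=h(s_1)+o(1)$ and $\int_\nu\alpha=o(1)$. Together with Lemma 10 {\sl ii)} and $e_j(s)\to0$, it also gives
$$\Big|\int b_0(X)\,d\nu-A(\gamma)\Big|\leq c_0\delta\,T(\nu)+o(1)\ .$$
By (5), inequality (1) applies to $b_0$ on $Y_s$. So the integral differs from $\lk(\nu,\gamma_s)$ by at most $\delta\,T(\nu)$. Since $h$, $h'$ and $A(\gamma_s)$ are continuous in $s$, the orbit set $\nu$ has all the required properties when $\ell$ is small.

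It follows that no point $s_1$ is a density point of a measurable hull of the set of levels where the proposition fails. By Lebesgue's density theorem this set has measure zero.
\qed

\noindent{\bf Proof of Theorem 8:} Let ${\cal S}\subset U\times\R_{>0}$ be the set of pairs $(x,T)$ such that $x$ lies on a regular orbit of minimal period $T$. Minimality of the period is an open condition in $\{\varphi^T(x)=x\}$. Thus ${\cal S}$ is an open subset of a real analytic set when $H$ is analytic. Otherwise it is a submanifold, by the implicit function theorem. In both cases it is a countable union of submanifolds. We discard the critical values of $H$ on these submanifolds, which form a null set by Sard's theorem.

Cover the regular points of $H$ on each submanifold by countably many product charts $(H,y)$. Each line $\{y={\rm const}\}$ with rational $y$ sweeps out an orbit cylinder. We obtain a countable family of cylinders such that, on each remaining level, every regular orbit is a smooth limit of orbits cut out by the family. We keep only the cylinders of null-homologous orbits.

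Apply Proposition 9 to every finite subfamily, over every rational interval on which its members are defined and disjoint. Use a basis of $H^1(U)$ for the forms $\alpha$, and use all $\eps=1/n$. This excludes countably many null sets.

For a level $s$ outside these sets, let $\gamma_1,\gamma_2,\dots$ be the distinct orbits cut out by the family. The list may be finite or empty. Cylinders through $\gamma_1,\dots,\gamma_n$ are disjoint over some rational interval containing $s$. Let $\nu_n$ be the corresponding orbit set for $\eps=1/n$. Then {\sl i)} holds, and {\sl ii)} holds for each $\gamma_i$. Lemma 3 {\sl ii)} and the bound on $T(\nu_n)$ extend {\sl ii)} to the limits of the $\gamma_i$.
\qed

\begin{co} For almost every $s$, and with $\gamma'$ running over the orbits on $Y_s$, we have $\sup A(\gamma')/T(\gamma')\geq h(s)/h'(s)$. Moreover, for every regular null-homologous orbit $\gamma\subset Y_s$,
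$$\inf_{\gamma'}\frac{h(s)\lk(\gamma',\gamma)-A(\gamma')A(\gamma)}{T(\gamma')}\ \leq\ 0\ \leq\ \sup_{\gamma'}\frac{h(s)\lk(\gamma',\gamma)-A(\gamma')A(\gamma)}{T(\gamma')}\ .$$
\end{co}
\pf The first claim follows from Theorem 8 {\sl i)}. For the second, note that $h(s)\lk(\nu_n,\gamma)-A(\nu_n)A(\gamma)\to0$. The periods $T(\nu_n)$ stay away from 0, because $A(\nu_n)\to h(s)>0$.
\qed

\section{The volume enclosed by an energy surface}

We return for a moment to the setting of Section 2, and assume $b_1(Y)=0$. We need to exchange two limits in a linking number. This is a continuity property of the linking form on invariant measures studied in [CI] and [G]. We include a proof of the version which we use.

\begin{lm} There are $c>0$ and a bounded symmetric Borel function $\Phi$ on $Y\times Y$, continuous outside $D=\{(x,\varphi^ax):|a|\leq c\}$, such that every orbit $\gamma$ has a linking form $\beta$ with
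$$\beta(X)(y)=\int\Phi(x,y)\,d\gamma(x)\qquad\hbox{for }y\notin\gamma\ .$$
In particular $|\lk(\mu,\gamma)|\leq\|\Phi\|_\infty T(\gamma)\mu(Y)$ for all invariant measures $\mu$.
\end{lm}
\pf Choose a metric, and let $\xi=X^\perp$ with its induced orientation. The map $(x,a,w)\mapsto(x,\varphi^a\exp_xw)$, with $w\in\xi_x$ and $|a|,|w|<2c$, gives coordinates near the diagonal. Let $\varpi$ be the angular form of a metric connection in $\xi$, with period 1 on the fiber circles. Put
$$\Theta_0:=f(|w|)\,g(a)\ \varpi\wedge da\ ,$$
where $f$ and $g$ have support in $(-c,c)$, $f=1$ near 0, and $\int g=1$. Since $d\varpi$ is pulled back from $Y$, the form $d\Theta_0$ extends across $D$ to a smooth closed 3-form. As $b_1(Y)=0$, there is a smooth 2-form $\Theta_1$ such that the differential of $\Theta:=\Theta_0+\Theta_1$ is a sum of 3-forms pulled back from the two factors.

Integrating $\Theta$ over $\gamma$ in the first variable therefore gives a closed 1-form on $Y\setminus\gamma$. It is smooth on $Y_\gamma$, because on $\gamma\times Y$ the section $w$ vanishes transversally along an open subset of $\gamma\times\gamma$. For a meridian $m$ shrinking to a point, $\int_{\gamma\times m}\Theta\to\int g=1$. So this 1-form is a linking form. In the same way $\int_{m\times\gamma}\Theta\to1$, and integration in the second variable also gives a linking form.

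Let $\Phi$ be the symmetrization of the function $\Theta((X,0),(0,X))$, extended by 0 on $D$. It is bounded, because both vector fields are tangent to $\{w=0\}$. The mean of the two linking forms is the required $\beta$. The bound on $\beta(X)$ extends by continuity to $\partial Y_\gamma$, which gives the last assertion.
\qed

\begin{pr} If orbit sets $\nu_n$ and $\nu'_n$ converge weakly to $\mu$ and $\mu'$, then
$$\lim\lk(\mu,\nu'_n)=\lim\lk(\mu',\nu_n)\ .$$
\end{pr}
\pf Write $\mu=\mu_a+\mu_c$, where $\mu_a=\sum w_\gamma\gamma$ is a countable sum and $\mu_c$ charges no periodic orbit. Decompose $\mu'$ in the same way. By Lemma 15 and the symmetry of the linking number of two orbits,
$$\lk(\mu,\nu_n')=\sum_\gamma w_\gamma\lk(\nu'_n,\gamma)+\int\Phi\ d(\nu_n'\times\mu_c)\ .$$
We can pass to the limit in the sum, by Lemma 3 {\sl i)} and dominated convergence. The finite invariant measure $\mu_c$ vanishes on every trajectory, so $D$ is a null set for $\mu'\times\mu_c$. Hence we can also pass to the limit in the integral. The result is
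$$\sum_{\gamma,\gamma'}w_\gamma w'_{\gamma'}\lk(\gamma',\gamma)+\int\Phi\ d(\mu_a\times\mu_c'+\mu_a'\times\mu_c+\mu_c'\times\mu_c)\ ,$$
which is symmetric in $\mu$ and $\mu'$.
\qed

\begin{thry} Let $H$ be as in Section 4, with $b_1(Y_s)=0$. Let $s$ be one of the levels provided by Theorem 8, and suppose that all orbits on $Y_s$ are regular, as is the case when $H$ is real analytic. Then there are sequences of orbit sets $\nu_n'$ with
$$\sup_nT(\nu_n')<\infty\ ,\qquad\lk(\nu'_n,\gamma)\to A(\gamma)\ \hbox{ for all orbits }\gamma\subset Y_s\ ,\eqno(8)$$
and \underline{every} such sequence satisfies
$$2\,{\rm Vol}(W_s)=\lim_nA(\nu'_n)=\lim_m\lim_n\lk(\nu_n',\nu_m')\ .$$
In particular, two such energy surfaces enclose the same volume if there is a bijection between their orbits which preserves $T$, $A$ and $\lk$.
\end{thry}
\pf The sequence $\nu_n$ of Theorem 8 satisfies (8). Let $\mu$ be a weak limit point of it, and let $\mu'$ be any weak limit point of $(\nu_n')$. By Lemma 3 {\sl i)}, we have $\lk(\mu,\gamma)=\lk(\mu',\gamma)=A(\gamma)$ for all $\gamma$. Along the corresponding subsequences, Proposition 16 gives
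$$\lim A(\nu_n')=\lim\lk(\mu,\nu_n')=\lim\lk(\mu',\nu_n)=\lim A(\nu_n)=h(s)\ .$$
Hence the whole sequence $A(\nu'_n)$ converges to $h(s)=2\,{\rm Vol}(W_s)$. By (8), the inner limit in the iterated limit equals $A(\nu_m')$. The last assertion holds because (8) involves only $T$, $A$ and $\lk$.
\qed

\noindent{\bf Example:} Let $H=\pi|z_1|^2/a+\pi|z_2|^2/b$ with $a/b$ irrational. The level $Y_1$ carries only two orbits $\gamma_1,\gamma_2$, so its Liouville measure is not a limit of orbit sets. The actions are $a$ and $b$, and
$$\lk(\gamma_1,\gamma_2)=1\ ,\qquad\lk(\gamma_1,\gamma_1)=a/b\ ,\qquad\lk(\gamma_2,\gamma_2)=b/a\ .$$
For $\nu=w_1\gamma_1+w_2\gamma_2$, each of the two equations $\lk(\nu,\gamma_k)=A(\gamma_k)$ reads $aw_1+bw_2=ab$. The solution is not unique, but every solution has action $ab=2\,{\rm Vol}(W_1)$.

\bigskip
\noindent{\bf References}
\medskip
{\small\parindent0cm

[A] Arnold, V. I.: {\it The asymptotic Hopf invariant and its applications}, Selecta Math. Soviet. 5, 1986.

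[B] Buchdahl, N.: {\it On compact K\"ahler surfaces}, Ann. Inst. Fourier 49, 1999.

[BHS] Bechara Senior, D.; Hryniewicz, U.; Salom\~ao, P.: {\it On the relation between action and linking}, J. Mod. Dyn. 17, 2021.

[C] Contreras, G.: {\it Average linking numbers of closed orbits of hyperbolic flows}, J. London Math. Soc. 51, 1995.

[CHR] Cristofaro-Gardiner, D.; Hutchings, M.; Ramos, V.: {\it The asymptotics of ECH capacities}, Invent. Math. 199, 2015.

[CI] Contreras, G.; Iturriaga, R.: {\it Average linking numbers}, Ergodic Theory Dynam. Systems 19, 1999.

[CS] Coles, S.; Sharp, R.: {\it Helicity, linking and the distribution of null-homologous periodic orbits for Anosov flows}, Nonlinearity 36, 2023.

[F] Fried, D.: {\it The geometry of cross sections to flows}, Topology 21, 1982.

[FH] Fish, J.; Hofer, H.: {\it Almost existence from the feral perspective and some questions}, Ergodic Theory Dynam. Systems 42, 2022.

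[G] Ghys, \'E.: {\it Right-handed vector fields \& the Lorenz attractor}, Japan. J. Math. 4, 2009.

[H] Hutchings, M.: {\it Mean action and the Calabi invariant}, J. Mod. Dyn. 10, 2016.

[HZ] Hofer, H.; Zehnder, E.: {\it Periodic solutions on hypersurfaces and a result by C. Viterbo}, Invent. Math. 90, 1987.

[I] Irie, K.: {\it Equidistributed periodic orbits of $C^\infty$-generic three-dimensional Reeb flows}, J. Symplectic Geom. 19, 2021.

[KM] Kronheimer, P.; Mrowka, T.: {\it The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1, 1994.

[L] Lamari, A.: {\it Le c\^one k\"ahl\'erien d'une surface}, J. Math. Pures Appl. 78, 1999.

[LL] Li, T.-J.; Liu, A.: {\it General wall crossing formula}, Math. Res. Lett. 2, 1995.

[LMS] Latschev, J.; McDuff, D.; Schlenk, F.: {\it The Gromov width of 4-dimensional tori}, Geom. Topol. 17, 2013.

[OT] Okonek, Ch.; Teleman, A.: {\it Seiberg-Witten invariants for manifolds with $b_+=1$, and the universal wall crossing formula}, Int. J. Math. 7, 1996.

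[P] Prasad, R.: {\it High-dimensional families of holomorphic curves and three-dimensional energy surfaces}, preprint, 2024.

[S] Struwe, M.: {\it Existence of periodic solutions of Hamiltonian systems on almost every energy surface}, Bol. Soc. Brasil. Mat. 20, 1990.

[T] Taubes, C. H.: {\it SW $\Rightarrow$ Gr: from the Seiberg-Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9, 1996.

[W] Weiler, M.: {\it Mean action of periodic orbits of area-preserving annulus diffeomorphisms}, J. Topol. Anal. 13, 2021.

}
\end{document}
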